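\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Endpoint Brascamp--Lieb inequalities via optimal transport]
{Endpoint Brascamp--Lieb inequalities of Fourier and Kakeya type via optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the endpoint Fourier--Brascamp--Lieb conjecture for every simple datum and for $C^{1,\alpha}$ submanifolds of arbitrary dimensions. For all other data we reduce the loss from a power of $\log R$ to a power of $\log\log R$. We also prove, for all data, the endpoint Kakeya--Brascamp--Lieb inequality for $C^2$ submanifolds, which contains a conjecture of Tao. The proofs estimate minors of the Hessian of a Brenier potential.
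\end{abstract}
\maketitle

\section{Introduction}

Brascamp and Lieb \cite{BL} introduced a common generalization of the inequalities of H\"older, Young and Loomis--Whitney. Lieb \cite{Lieb} showed that its best constant is determined by Gaussians, and Barthe \cite{Barthe} found a proof of this by optimal transport. Harmonic analysis requires perturbed versions of the inequality, in which parallel planes are replaced by families of plates or by waves. These have been studied by heat flow, by induction on scales and by the polynomial method.

Here we use optimal transport to obtain endpoint estimates for the perturbed versions.

Let $L_j:\R^n\to\R^{n_j}$, $1\le j\le m$, be linear surjections, with $n_j\geq1$, and let $p_j>0$. Denote by $\BL(\mathbf L,\mathbf p)$ the best constant in
\begin{equation}\label{bl}
\int_{\R^n}\prod_j f_j(L_jx)^{p_j}dx\le \BL(\mathbf L,\mathbf p)\prod_j\Big(\int f_j\Big)^{p_j},\qquad f_j\ge0 .
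\end{equation}
By \cite{BCCT}, it is finite exactly when
\begin{equation}\label{finite}
\sum_j p_jn_j=n,\qquad \dim H\le\sum_jp_j\dim L_jH\quad\text{for all subspaces }H\subset\R^n .
\end{equation}
It is then bounded near $\mathbf L$, by \cite{BBFL}. The datum $(\mathbf L,\mathbf p)$ is called \emph{simple} if, in addition, the inequality in \eqref{finite} is strict for $H\ne\{0\},\R^n$. For example, orthogonal projections with $\sum p_jL_j^*L_j=I$ and with no nontrivial common invariant subspace form a simple datum.

Let $\Sigma_j$ be an immersion of a neighbourhood $U_j$ of $0\in\R^{n_j}$ into $\R^n$, and put
$$\mathcal E_jf(x)=\int_{U_j}e^{ix\cdot\Sigma_j(\xi)}f(\xi)\,d\xi,\qquad L_j=d\Sigma_j(0)^* .$$
Assume \eqref{finite}, take the $U_j$ small, and consider
\begin{equation}\label{fbl}
\int_{B(0,R)}\prod_j|\mathcal E_jf_j|^{2p_j}dx\le C(R)\prod_j\|f_j\|_{L^2(U_j)}^{2p_j}.
\end{equation}
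If the $\Sigma_j$ are linear, this follows from \eqref{bl} and Plancherel's theorem.

The endpoint Fourier--Brascamp--Lieb conjecture asserts that $C(R)$ can be taken independent of $R$; see \cite{BBFL,BB}. It grew out of the multilinear restriction conjecture of Bennett, Carbery and Tao \cite{BCT}. Bennett, Bez, Flock and Lee \cite{BBFL} proved \eqref{fbl} with $C(R)=C_\epsilon R^\epsilon$. Zhang \cite{Zhang} extended the endpoint multilinear Kakeya theorem of Guth \cite{Guth} to all data (see also \cite{ZK}), which improves the loss to a power of $\log R$. For $n$ hypersurfaces, Tao \cite{Tao} removed the loss away from the endpoint. He did the same for the Kakeya inequality for curved tubes, and conjectured that the latter also holds at the endpoint. The polynomial method gives this only for algebraic curves of bounded degree.

Our main result settles the Fourier--Brascamp--Lieb conjecture for simple data.

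\begin{theorem}\label{main}
Let $\Sigma_j\in C^{1,\alpha}$, $0<\alpha\le1$, and let $(\mathbf L,\mathbf p)$ be simple. If the $U_j$ are small enough, then
$$\int_{\R^n}\prod_j|\mathcal E_jf_j|^{2p_j}dx\le C\prod_j\|f_j\|_{L^2(U_j)}^{2p_j}.$$
\end{theorem}

For the remaining data we gain a logarithm.

\begin{theorem}\label{loglog}
Let $\Sigma_j\in C^{1,\alpha}$ and $\BL(\mathbf L,\mathbf p)<\infty$. If the $U_j$ are small enough, then \eqref{fbl} holds for all $R\ge100$ with $C(R)=C(\log\log R)^C$.
\end{theorem}

The curved Kakeya inequality holds without loss for all data.

\begin{theorem}\label{kak}
Let $a\ge1$, let $V\subset B(0,a)$ be open, and put $V'=\{x:B(x,1/a)\subset V\}$. Let $\Phi_{j,\omega}:V\to\R^{n_j}$ be $C^2$ maps depending measurably on a point $\omega$ of a $\sigma$-finite measure space $(\Omega_j,\mu_j)$. Suppose that their first and second derivatives are bounded by $a$, that the singular values of $d\Phi_{j,\omega}$ are at least $1/a$, and that
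$$\BL\big((d\Phi_{j,\omega_j}(x))_j,\mathbf p\big)\le a\qquad\text{for all }x,\omega_1,\dots,\omega_m .$$
Then, for jointly measurable $f_{j,\omega}\ge0$ and with $C=C(n,\mathbf p,a)$,
$$\int_{V'}\prod_j\Big(\int f_{j,\omega}(\Phi_{j,\omega}(x))\,d\mu_j\Big)^{p_j}dx\le C\prod_j\Big(\int\|f_{j,\omega}\|_{L^1}\,d\mu_j\Big)^{p_j}.$$
\end{theorem}

Tao's conjecture is the case $m=n$, $n_j=n-1$, $p_j=\frac1{n-1}$, $f_{j,\omega}=1_{B(0,t)}$. When each $\Omega_j$ is a point, one recovers the nonlinear Brascamp--Lieb inequality of \cite{BBBCF}, apart from its sharp constant.

We stress that we do not prove the Fourier conjecture for data that are not simple, such as the Loomis--Whitney datum. For these we obtain only Theorem \ref{loglog}. Simplicity is used only through Fact (a) below.

Our starting point is the proof of higher order isoperimetric inequalities by Chang and Wang \cite{CW}. They transport a domain to a ball and pass from the Jacobian to intermediate minors of the Hessian of the potential. They then bound these minors using only the size of the gradient and the fact that Newton tensors are divergence free. We use the minors along the normal planes of the submanifolds. When these planes are lines, this is the mechanism of Serre's compensated integrability \cite{Serre}, and that case of Theorem \ref{kak} is close to his inequality; see also \cite{DP} for Kakeya-type bounds from divergence estimates. The additional difficulty in Theorem \ref{main} is that a wave resembles a fixed family of planes only over a limited range of scales. The usual induction loses a constant on each of $\log\log R$ ranges. We avoid this by passing the potential itself from one range to the next, localized to its own sections. Round sections cause no loss, and eccentric ones give a gain.

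No regularity theory for the transport map is needed. We mollify it and work with smooth convex functions.

\section{Preliminaries}

Put $P=\sum p_j$, $\theta=1-1/P$, $N_j=\ker L_j$ and $k_j=n-n_j$. Then
\begin{equation}\label{scale}
\sum_jp_jk_j=n(P-1).
\end{equation}
If $P=1$, then all $k_j=0$, and the theorems follow from H\"older's inequality together with Plancherel's theorem or a change of variables. So we assume $P>1$.

Implicit constants depend only on the fixed data in the theorems. We write $A|_N$ for the restriction of a quadratic form to a subspace or affine plane, $\pi_N$ for orthogonal projection, and $w(x)=(1+|x|)^{-20n}$. In dimension zero, determinants and volumes equal $1$. We fix neighbourhoods $\mathcal N_j$ of $N_j$ in the Grassmannian on which the Brascamp--Lieb constants of the projections with these kernels are bounded.

\subsection{Optimal transport}
For a surjection $L$ and a positive definite $A$, the Schur complement formula gives
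$$\Delta_L(A):=\det(LL^*)\det(A|_{\ker L})=\det A\,\det(LA^{-1}L^*).$$
Test \eqref{bl} with $f_j(z)=e^{-\pi\langle A_jz,z\rangle}$, where $A_j=(L_jA^{-1}L_j^*)^{-1}$. The matrix $\tilde A=\sum p_jL_j^*A_jL_j$ has $\tr(A^{-1}\tilde A)=n$, so $\det\tilde A\le\det A$. We obtain the following substitute for the arithmetic-geometric mean inequality:
\begin{equation}\label{amgm}
\prod_j\Delta_{L_j}(A)^{p_j}\ge\BL(\mathbf L,\mathbf p)^{-2}(\det A)^{P-1}.
\end{equation}

Let $M$ and $G$ be compactly supported probability densities on $\R^n$. By Brenier \cite{Brenier} and McCann \cite{McCann}, there is a convex $\phi:\R^n\to\R$, with gradient in the convex hull of $\supp G$, such that
\begin{equation}\label{ma}
G(\nabla\phi)\det D^2\phi=M\quad\text{a.e. on }\{M>0\}.
\end{equation}
Here $D^2\phi$ is the Alexandrov Hessian. The gradients and Hessians of the mollifications of $\phi$ converge to $\nabla\phi$ and $D^2\phi$ almost everywhere. Take $G$ uniform on the unit ball and $M=F^P/\int F^P$. Fatou's lemma and a truncation of $F$ show that every measurable $F\ge0$ satisfies
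\begin{equation}\label{dual}
\|F\|_{L^P}\lesssim\sup\Big\{\int F(\det D^2\phi)^\theta:\ \phi\text{ smooth and convex},\ |\nabla\phi|\le1\Big\}.
\end{equation}
The gradient of a $C^2$ convex function $\varphi$ is injective on the set where the Hessian is nonsingular. Hence, for $h\ge0$,
\begin{equation}\label{area}
\int_Uh(\nabla\varphi)\det D^2\varphi\le\int_{\nabla\varphi(U)}h .
\end{equation}

\begin{proof}[Proof of Theorem \ref{kak}]
Let $\phi$ be as in \eqref{dual}. Let $X$ parametrize a graph $Z$ over a $k$-dimensional ball of radius at most $1$ about the origin, with $|DX|+|D^2X|\lesssim1$. We have
$$D^2(\phi\circ X)=DX^*\,D^2\phi\,DX+\nabla\phi\cdot D^2X .$$
Thus $\varphi=\phi\circ X+C|\cdot|^2$ has bounded gradient and satisfies $D^2\varphi\ge DX^*D^2\phi\,DX$. The area element of a graph is at least $1$, so \eqref{area} gives
\begin{equation}\label{mass}
\int_Z\det(D^2\phi|_{TZ})\lesssim1 .
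\end{equation}
By the implicit function theorem, each set $V'\cap\Phi_{j,\omega}^{-1}(z)$ is covered by a bounded number of such graphs lying in the fibre.

Let $\rho_j=\int f_{j,\omega}\circ\Phi_{j,\omega}\,d\mu_j$, and let $\tau_j$ be the same integral with the extra factor $\det(D^2\phi|_{\ker d\Phi_{j,\omega}})$. The coarea formula and \eqref{mass} give $\int_{V'}\tau_j\lesssim\int\|f_{j,\omega}\|_1d\mu_j$. By \eqref{amgm},
$$\prod_j\rho_j^{p_j/P}\,(\det D^2\phi)^\theta\lesssim\prod_j\tau_j^{p_j/P}\le\sum_j\tau_j .$$
Normalize $\int\|f_{j,\omega}\|_1d\mu_j=1$, integrate over $V'$, and use \eqref{dual}.
\end{proof}

We shall need the flat case, which is due to Zhang \cite{Zhang}. If $\nu_j$ is a measure of mass $|\nu_j|$ on affine planes with directions in $\mathcal N_j$, then for $s>0$
\begin{equation}\label{flat}
s^{-n}\int_{B(0,2)}\prod_j\Big(\int w\big(\dist(x,\Pi)/s\big)d\nu_j(\Pi)\Big)^{p_j}dx\lesssim\prod_j|\nu_j|^{p_j}.
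\end{equation}

\subsection{Waves and planes}
Fix $j$, omit it from the notation, and write $d=n_j$ and $x=(y,t)\in N^\perp\oplus N=\R^d\times\R^k$. After a translation and a reparametrization, $\Sigma(\xi)=(\xi,g(\xi))$ with $g(0)=0$ and $\nabla g(0)=0$. We shrink $U$ and cut off $g$. Then $U$ lies in the unit ball, $g$ is defined on $\R^d$, and the $d\times k$ matrix $v(\xi)=\nabla g(\xi)$ is $\alpha$-H\"older and uniformly as small as we wish. In particular $|v|\le1$, and the normal spaces $\{y+v(\xi)t=0\}$ belong to $\mathcal N$.

Since $g$ is rough, the operator $g(D)$ is poorly localized. We correct this by adding components to the wave. Let $\eta$ be a real even Schwartz function with $\int\eta=1$ and compactly supported Fourier transform. Put $g^{(l)}=g*2^{ld}\eta(2^l\cdot)$, so that $|g-g^{(l)}|\lesssim2^{-l(1+\alpha)}$. For $l\ge1$ and $1\le b\le k$ set
$$q_{l,b}=c\,2^{l(1+\alpha/2)}\big(g_b^{(l)}-g_b^{(l-1)}\big),$$
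with $c>0$ so small that $|q_{l,b}|\le2^{-1-l\alpha/2}$. Let $\mathbf m(\xi)\in\ell^2$ be the vector of all monomials in the numbers $q_{l,b}(\xi)$, including the monomial $1$. Then $|\mathbf m|^2=\prod(1-q_{l,b}^2)^{-1}\lesssim1$. Moreover
\begin{equation}\label{shift}
q_{l,b}(\xi)\,\mathbf m(\xi)=Z_{l,b}\,\mathbf m(\xi),
\end{equation}
where $Z_{l,b}$ is a shift operator of norm $1$ that does not depend on $\xi$. Define
$$u_j=\mathcal E_j(\mathbf m_jf_j),\qquad F=\prod_j|u_j|^{2p_j/P}.$$
Then $|\mathcal Ef|\le|u|$, and $\|u(\cdot,t)\|_2\lesssim\|f\|_2$ for every $t$.

Fix a real even smooth function $\zeta$, supported in the unit ball of $\R^d$, with $\|\zeta\|_2=1$. The windowed Fourier transform
$$V_\ell h(z,\xi)=(2\pi\ell)^{-d/2}\int h(y)\,\zeta\big((y-z)/\ell\big)e^{-iy\cdot\xi}dy$$
is an isometry from $L^2(\R^d)$ into $L^2(\R^{2d})$. Let $B$ be the ball with centre $x_0=(y_0,t_0)$ and radius $R\ge1$. Its \emph{energy} is
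$$e(B)=\int|u(y,t_0)|^2\,w\big((y-y_0)/R\big)dy .$$
Let $\nu_B$ be the image of $1_{|z-y_0|\le10R}\,|V_{\sqrt R}[u(\cdot,t_0)](z,\xi)|^2dz\,d\xi$ under the map
$$(z,\xi)\longmapsto\Pi=\{(y,t):y+v(\xi)(t-t_0)=z\}.$$
We call $((z-y_0)/R,v)$ the \emph{$B$-coordinates} of such a plane. Clearly $|\nu_B|\lesssim e(B)$.

For a cutoff $\chi$ and a smooth convex $\phi$, put
$$\Psi_\chi(\Pi)=\int_\Pi\chi\det(D^2\phi|_\Pi),\qquad\|\chi\|_B=\|\chi(x_0+R\,\cdot)\|_{C^2}.$$
Finally let $\beta=\alpha/(8n^2+24)$ and $\gamma=\beta/(30n)$. We shall deduce Theorem \ref{main} from the following stronger inequality, which is better suited to induction.

\begin{theorem}\label{strong}
Let $(\mathbf L,\mathbf p)$ be simple. There is a constant $C$ with the following property. Let $B$ have radius $R\ge1$. Let $\chi$ be smooth and supported in $\bar B$, with $0\le\chi\le1$ and $\|\chi\|_B\le R^\gamma$. Let $\phi$ be smooth and convex, with $|\nabla\phi|\le\Lambda$ on $\supp\chi$, where $\Lambda>0$. Then
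\begin{equation}\label{bell}
\int\chi F(\det D^2\phi)^\theta\le C\sum_j\Big(\int\Psi_\chi\,d\nu_{j,B}+R^{-\gamma}\Lambda^{k_j}e_j(B)\Big).
\end{equation}
\end{theorem}

Let $\mathcal C(R)$ be the best constant in \eqref{bell} over all $f_j$, $\chi$, $\phi$, $\Lambda$ and all radii in $[1,R]$. Take for $\chi$ a small fixed multiple of a standard cutoff, and take $\Lambda=1$. Then $\Psi_\chi\lesssim1$ by \eqref{area}. Using \eqref{dual}, and multiplying the $f_j$ by suitable constants, we get
\begin{equation}\label{local}
\|F\|_{L^P(\frac12B)}\lesssim\mathcal C(R)\prod_je_j(B)^{p_j/P}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{strong}, $\mathcal C(R)$ is bounded. Since $e_j(B)\lesssim\|f_j\|_2^2$, it remains to let $R\to\infty$ in \eqref{local}.
\end{proof}

The next proposition compares the measures $\nu_B$ at two scales. It is a form of Egorov's theorem and does not use simplicity.

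\begin{proposition}\label{egorov}
Let $B$ have radius $R\geq1$. Let $B'=B(x',rR)$, where $x'\in2B$ and $R^{-1/2}\le r\le1$.
\begin{enumerate}
\item[(i)] $|u|^2\lesssim e(B)$ on $B$.
\item[(ii)] Let $\Psi$ be a function of planes with $|v|\le1$ that vanishes on the planes missing $B'$. If $\Psi$ is bounded by $X$ and is $X$-Lipschitz in the $B$-coordinates, then
$$\Big|\int\Psi\,d\nu_{B'}-\int\Psi\,d\nu_B\Big|\lesssim XR^{-\beta}e(B).$$
\item[(iii)] $\displaystyle e(B')\lesssim\int w\Big(\frac{\dist(x',\Pi)}{rR}\Big)d\nu_B+\big(r^{20n}+r^{-1}R^{-\beta}\big)e(B)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Translate so that $x_0=0$. Put $u_0=u(\cdot,0)$, and let $|t|\le2R$.

We first localize the wave. Choose the largest $l\ge0$ with $2^l\le R^{1-\alpha/4}$, and put $T=e^{it\cdot g^{(l)}(D)}$. By \eqref{shift},
\begin{equation}\label{point}
Tu_0(y)=e^{-iZ(t)}u(y,t),\qquad\|Z(t)\|\lesssim R\,2^{-l(1+\alpha/2)}\lesssim R^{-\alpha/8},
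\end{equation}
where $Z(t)=c^{-1}\sum_{l'>l}\sum_bt_b2^{-l'(1+\alpha/2)}Z_{l',b}$ acts on $\ell^2$.

The function $g^{(l)}$ is entire, and $|\operatorname{Im}g^{(l)}(\xi+i\tau)|\lesssim|\tau|$ for $|\tau|\le2^{-l}$. Hence $\|e^{\tau\cdot y}Te^{-\tau\cdot y}\|_{2\to2}\le e^{CR|\tau|}$ for these $\tau$. For cubes $q,q'$ of side $R$ it follows that
$$\|1_qT1_{q'}\|_{2\to2}\le\min\big\{1,\exp\big(-2^{-l}(\dist(q,q')-CR)\big)\big\}.$$
Note that $2^{-l}R\ge R^{\alpha/4}$. Schur's test and \eqref{point} give
\begin{equation}\label{energy}
\int|u(y,t)|^2w(y/R)\,dy\lesssim e(B).
\end{equation}
This implies (i), since $u(\cdot,t)$ has spectrum in the unit ball.

Let $h=u_01_{|y|\le C_1R}$ with $C_1$ large. Then $\|h\|_2^2\lesssim e(B)$. By the bound for cubes, $T(u_0-h)$ has $L^2$ norm $O(R^{-1}e(B)^{1/2})$ on $\{|y|\le5R\}$. Also $\|T-e^{it\cdot g(D)}\|\lesssim R^{-\alpha/8}$. Together with \eqref{point} and \eqref{energy}, this gives
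\begin{equation}\label{cut}
\|u(\cdot,t)-e^{it\cdot g(D)}h\|_{L^2(|y|\le5R)}\lesssim R^{-\alpha/8}e(B)^{1/2}.
\end{equation}

Now write $x'=(y',t)$ and $h_t=e^{it\cdot g(D)}h$. Describe a plane by $v$ and by its point $(z',t)$, so that $z'=z-vt$. By \eqref{cut}, part (ii) reduces to
\begin{multline}\label{eg}
\iint\Psi\Big(\frac{z'}R,v(\xi)\Big)|V_{\ell'}h_t|^2dz'd\xi\\
=\iint\Psi\Big(\frac{z-v(\xi)t}R,v(\xi)\Big)|V_\ell h|^2dz\,d\xi+O(XR^{-\beta}\|h\|_2^2),
\end{multline}
where $\ell,\ell'\in[R^{1/4},R^{1/2}]$. If $\vartheta$ is unimodular and $\alpha$-H\"older, Plancherel's theorem gives
\begin{multline*}
\iint e^{ia\cdot z/R}\vartheta(\xi)|V_\ell h|^2dz\,d\xi\\
=\int\vartheta(\xi)\big\langle\hat h(\xi),\hat h(\xi+a/R)\big\rangle d\xi+O\big([\vartheta]_\alpha\ell^{-\alpha}+|a|\ell/R\big)\|h\|_2^2 .
\end{multline*}
Replacing $h$ by $h_t$ multiplies the last integrand by
$$e^{it\cdot(g(\xi)-g(\xi+a/R))}=e^{-ia\cdot v(\xi)t/R}+O(|a|^{1+\alpha}R^{-\alpha}).$$
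So for $\Psi(z,v)=e^{ia\cdot z+ib\cdot v}$, the two integrals in \eqref{eg} differ by at most $C(1+|a|+|b|)^2R^{-\alpha/4}\|h\|_2^2$.

A general $\Psi$ extends to an $O(X)$-Lipschitz function of at most $n^2$ variables with bounded support. Mollify it at scale $R^{-\beta}$ and use Fourier inversion. The total error is $O(XR^{-\beta}+XR^{\beta(n^2+2)-\alpha/4})\|h\|_2^2$. This proves \eqref{eg} and (ii).

If $\Psi$ does not depend on $v$, the same argument applies with $\int\Psi(y/R)|h_t(y)|^2dy$ on the left of \eqref{eg}. Apply this to $w((y-y')/rR)$, multiplied by a cutoff that equals $1$ for $|y-y'|\le R/2$ and vanishes for $|y-y'|\ge R$. Here $X\lesssim r^{-1}$. The remaining part of $e(B')$ is $O(r^{20n}e(B))$ by \eqref{energy}. This gives (iii).
\end{proof}

\subsection{Elementary facts}
The \emph{eccentricity} of an ellipsoid is the ratio of its longest axis to its shortest.

\medskip
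\noindent\textbf{Fact (a).} \emph{Let $(\mathbf L,\mathbf p)$ be simple. After shrinking the $\mathcal N_j$, there is $\kappa>0$ such that every ellipsoid $W$ of eccentricity $K$ satisfies}
$$\prod_j|\pi_{N_j'}W|^{p_j}\gtrsim K^\kappa|W|^{P-1}\qquad\text{\emph{for all} }N_j'\in\mathcal N_j .$$

\begin{proof}
We follow the selection of bases in \cite{BCCT,BBFL}. Given an orthonormal basis, let $H_r$ be the span of its first $r$ vectors. Let $I_j$ be the set of indices $r$ at which $\dim(N_j\cap H_r)$ increases. The coordinate projection $N_j\to\R^{I_j}$ is invertible. Put
$$s_r=(P-1)r-\sum_jp_j|I_j\cap[1,r]|=\sum_jp_j\dim L_jH_r-r .$$
Then $s_0=s_n=0$. The other $s_r$ are positive and have finitely many possible values, so they are at least some $\kappa>0$. By compactness of $O(n)$, we can shrink the $\mathcal N_j$ so that every basis admits sets $I_j$ with these properties of the $s_r$, and with $|\det(N_j'\to\R^{I_j})|\ge c$ for all $N_j'\in\mathcal N_j$.

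Use the principal axes of $W$, with lengths $\lambda_1\le\dots\le\lambda_n$. The Cauchy--Binet formula gives $|\pi_{N_j'}W|\gtrsim\prod_{r\in I_j}\lambda_r$. Therefore
$$\frac{\prod_j|\pi_{N_j'}W|^{p_j}}{|W|^{P-1}}\gtrsim\prod_{r=1}^n\lambda_r^{s_{r-1}-s_r}=\prod_{r=1}^{n-1}\Big(\frac{\lambda_{r+1}}{\lambda_r}\Big)^{s_r}\ge K^\kappa .\qedhere$$
\end{proof}

For simple data, the $\mathcal N_j$ are chosen in this way before the $U_j$ are fixed. In the next two facts, $\phi$ is smooth and convex with $|\nabla\phi|\lesssim1$ on $B(0,2)$.

\medskip
\noindent\textbf{Fact (b).} \emph{For every plane $\Pi$ we have $\int_{\Pi\cap B(0,2)}\det(I+D^2\phi|_\Pi)\lesssim1$.}

\smallskip
This is \eqref{area} for the restriction of $\phi+|x|^2/2$ to $\Pi$.

\medskip
\noindent\textbf{Fact (c).} \emph{Let $\chi$ be supported in the closed unit ball $B$. Then $\Psi_\chi$ is $O(\|\chi\|_{C^2})$-Lipschitz in the $B$-coordinates, and $|\Psi_\chi(\Pi+z)-\Psi_\chi(\Pi)|\lesssim|z|\,\|\chi\|_{C^2}$ for $z\in\R^n$.}

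\begin{proof}
This is clear for $k=0$. For $k\geq1$, let $X_s:\R^k\to\R^n$ be a family of affine isometries whose speed is bounded at the points mapped into $B$. Put $\varphi_s=\phi\circ X_s$ and $\chi_s=\chi\circ X_s$. The Newton tensor $T_{k-1}(D^2\varphi_s)$, which is the cofactor matrix, is divergence free. Two integrations by parts give
$$\frac d{ds}\int\chi_s\det D^2\varphi_s=\int\dot\chi_s\det D^2\varphi_s+\int\dot\varphi_s\,\tr\big(T_{k-1}(D^2\varphi_s)D^2\chi_s\big).$$
Both integrands are $O(\|\chi\|_{C^2}\det(I+D^2\varphi_s))$. Now apply Fact (b).
\end{proof}

\section{Proof of Theorem \ref{strong}}

Proposition \ref{egorov}(i), H\"older's inequality, \eqref{area} and \eqref{scale} show that $\mathcal C(R)$ is finite for each $R$. We shall prove the following recursive inequality.

\begin{proposition}\label{step}
There are $c>0$ and $R_0>1$ such that, for balls of radius $R\ge R_0$, inequality \eqref{bell} holds with the constant $(1+R^{-c})\,\mathcal C(R^{1-3\gamma})$.
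\end{proposition}

Theorem \ref{strong} follows from this. Indeed, define $R_{l+1}^{1-3\gamma}=R_l$. Then $\mathcal C(R_{l+1})\le(1+R_l^{-c})\mathcal C(R_l)$, and the product of these factors converges.

We turn to the proof of Proposition \ref{step}. Put
$$\e=R^{-\gamma},\qquad h=\e^8,\qquad K=\e^{-1/(8n)},\qquad\mathcal C'=\mathcal C(\e^3R).$$
Thus $R^{-\beta}=\e^{30n}$. Write $\nu_j=\nu_{j,B}$ and $e_j=e_j(B)$.

Replace $\phi$ by $\phi/\Lambda$ and $f_j$ by $\Lambda^{k_j/2}f_j$. By \eqref{scale}, this reduces us to $\Lambda=1$. Next rescale $B$ to the unit ball, replacing $\phi$ by $R^{-1}\phi(x_0+R\,\cdot)$ and $F$ by $R^{n/P}F(x_0+R\,\cdot)$. The integrals in \eqref{bell} and the $L^P$ norms of $F$ are unchanged. Energies and measures of rescaled balls will mean those of the original balls. For $x\in2B$ and $\e^9\le r\le\e^3$, Proposition \ref{egorov}(iii) becomes
\begin{equation}\label{child}
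e_j(B(x,r))\lesssim\int w\big(\dist(x,\Pi)/r\big)d\nu_j+\e^{20n}e_j .
\end{equation}

The convex function $\inf_y(\phi(y)+2|x-y|)$ agrees with $\phi$ near $\supp\chi$. By mollifying it and passing to the limit, we may assume that $|\nabla\phi|\le2$ everywhere. Now add $\e^2|x|^2/2$ to $\phi$. This increases the left side of \eqref{bell}, and by Fact (b) it changes $\Psi_\chi$ by $O(\e^2)$. Hence we may assume that
$$D^2\phi\ge\e^2I\ \text{ on }\R^n,\qquad|\nabla\phi|\lesssim1\ \text{ on }3B,$$
provided that we prove
\begin{equation}\label{goal}
\int\chi F(\det D^2\phi)^\theta\le\mathcal C'\sum_j\Big((1+C\e^{c})\int\Psi_\chi\,d\nu_j+C\e^2e_j\Big).
\end{equation}
For large $R$ we have $C\e^2\le\e$, so \eqref{goal} gives the proposition.

We decompose $\chi$ along the symmetric sections
$$S(x)=\{y:\phi(x+y)+\phi(x-y)-2\phi(x)\le h\}.$$
These are analogues of the Macbeath regions of convex geometry, and the covering below is the usual one for such regions; compare \cite{ELR}. They are convex and symmetric, and
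$$B(0,c\e^8)\subset S(x)\subset\bar B(0,\e^3)\qquad\text{for }x\in2B .$$
If $\ell_x$ is the tangent affine function at $x$, then
\begin{equation}\label{height}
0\le\phi-\ell_x\le h\quad\text{on }x+S(x).
\end{equation}
Let $x'\in x+\frac12S(x)$ and $y\in\frac12S(x)$. By \eqref{height}, the second difference at $x'$ with increment $y$ is at most $2h$. By convexity, $\frac14S(x)\subset S(x')$. Applying this also with $x$ and $x'$ exchanged, we get
\begin{equation}\label{slow}
\tfrac14S(x)\subset S(x')\subset4S(x)\qquad\text{for }x'\in x+\tfrac18S(x).
\end{equation}

Let $c_0=(17\cdot64\sqrt n)^{-1}$. Choose a maximal family of points $x_i\in\supp\chi$ for which the sets $x_i+c_0S(x_i)$ are disjoint. There are $O(\e^{-8n})$ of them. By John's theorem, there are centred ellipsoids $S_i$ with $S_i\subset S(x_i)\subset\sqrt nS_i$. Put
$$Q_i=x_i+\tfrac1{64}S_i,\qquad W_i=hS_i^\circ,\qquad m_i=\chi(x_i)+\e^2 .$$
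Here $S_i^\circ$ is the polar body, and dilates of $Q_i$ will be taken about $x_i$.

If $x+c_0S(x)$ meets $x_i+c_0S(x_i)$, then $S(x)\subset16S(x_i)$ by \eqref{slow}, and so $x\in Q_i$. Thus the $Q_i$ cover $\supp\chi$. If $x\in8Q_i$, then $x_i+c_0S(x_i)$ lies in $x+S(x)$ and has comparable volume. Thus the sets $8Q_i$ have bounded overlap. From \eqref{height} and $\|\chi\|_{C^2}\le\e^{-1}$ we also have
\begin{equation}\label{grad}
\nabla\phi(2Q_i)\subset\nabla\phi(x_i)+2W_i,\qquad W_i\subset B(0,C),\qquad\chi\le m_i\ \text{ on }2Q_i .
\end{equation}

Let $\eta_i$ be an affine image of a fixed bump function, equal to $1$ on $Q_i$ and supported in $2Q_i$. Put $\chi_i=\chi\eta_i\prod_{i'<i}(1-\eta_{i'})$. Then $\sum\chi_i=\chi$. By \eqref{slow} and the bounded overlap, $\chi_i/m_i$ has bounded $C^2$ norm in the coordinates in which $Q_i$ is the unit ball.

The following lemma plays the part of the bound on the degree of the polynomial in \cite{Guth}.

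\begin{lemma}\label{pack}
For every plane $\Pi$ with direction $N$,
$$\sum_{i:\ \Pi\cap4Q_i\ne\emptyset}m_i\,|\pi_NW_i|\lesssim\Psi_\chi(\Pi)+\e^2 .$$
\end{lemma}

\begin{proof}
Let $k=\dim N$. For $k=0$ the claim follows from the bounded overlap, so let $k\ge1$. Put $\varphi=\phi|_\Pi$. For each $i$ in the sum, choose $z_i\in\Pi\cap4Q_i$ and set
$$T_i=S(z_i)\cap N,\qquad D_i=\{q\in N:\varphi(z)\ge\varphi(z_i)+q\cdot(z-z_i)-h\text{ for all }z\in\Pi\}.$$
Polars and volumes are now taken in $N$.

Let $y\in\partial T_i$. On the line $z_i+sy$, the affine function
$$\varphi(z_i)-h+s\big(\varphi(z_i+y)-\varphi(z_i)\big)$$
lies below $\varphi$. For $s\le1$ it lies below the tangent at $z_i$, by \eqref{height}, and for $s\ge1$ we use convexity. By the Hahn--Banach theorem it extends to an affine minorant of $\varphi$, whose slope $q^+$ belongs to $D_i$. In the same way $-y$ gives $q^-\in D_i$, and $(q^+-q^-)\cdot y=h$. Hence $D_i-D_i\supset hT_i^\circ$. By John's theorem, $D_i$ contains $q_i+\frac h{2k}T_i^\circ$ for some $q_i$. Put
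$$D_i'=q_i+\tfrac h{4k}T_i^\circ .$$
The polar of a section is the projection of the polar. So \eqref{slow} gives $|D_i'|\gtrsim|\pi_NW_i|$.

For $q\in N$, let $Y_q\subset\Pi$ be the set where $\varphi(z)-q\cdot z$ exceeds its minimum by at most $4h$. We claim that
\begin{equation}\label{sandwich}
z_i+T_i\subset Y_q\subset z_i+20k\,T_i\qquad\text{for }q\in D_i' .
\end{equation}
Since $q\in D_i$, the value at $z_i$ is within $h$ of the minimum. By \eqref{height}, we also have $|(q-\nabla\varphi(z_i))\cdot y|\le2h$ on $T_i$. One more use of \eqref{height} gives the first inclusion. If $z\in Y_q$ and $q'\in D_i$, then $(q'-q)\cdot(z-z_i)\le5h$. Since $q'-q$ can be any point of $\frac h{4k}T_i^\circ$, the second inclusion follows.

By \eqref{slow} and \eqref{sandwich}, if $q\in D_i'$, then $z_i+\frac1{16}(S_i\cap N)$ lies in $8Q_i\cap Y_q$ and has volume at least $c|Y_q|$. Since the $8Q_i$ have bounded overlap, so do the $D_i'$.

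Finally, the minimum point $z_q\in Y_q$ satisfies $\nabla\varphi(z_q)=q$. If $q\in D_i'$, then $|z_q-x_i|\lesssim\e^3$, and so $m_i\lesssim\chi(z_q)+\e^2$. Changing variables from $q$ to $z_q$, we obtain
$$\sum_im_i|D_i'|\lesssim\int_{\Pi\cap2B}(\chi+\e^2)\det D^2\varphi\lesssim\Psi_\chi(\Pi)+\e^2 .\qedhere$$
\end{proof}

Call $i$ \emph{round} if the eccentricity of $Q_i$, which equals that of $W_i$, is at most $K$. Otherwise call $i$ \emph{eccentric}. Write the left side of \eqref{goal} as $I_1+I_2$, where $I_1$ collects the $\chi_i$ with $i$ round and $I_2$ the rest.

\begin{lemma}\label{round}
$\displaystyle I_1\le\mathcal C'\sum_j\Big((1+C\e^{1/4}\log R)\int\Psi_\chi\,d\nu_j+C\e^2e_j\Big)$.
\end{lemma}

\begin{proof}
All sums in $i$ are over round indices. Let $B_i=B(x_i,r_i)$ be the ball circumscribed about $2Q_i$. Then $\e^8\lesssim r_i\le\e^3$, and
$$\|\chi_i/m_i\|_{B_i}\le CK^2\le\e^{-1/2}\le(r_iR)^\gamma .$$
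So we may apply \eqref{bell} on $B_i$, with constant $\mathcal C'$, to $\chi_i/m_i$ and $\phi-\ell_{x_i}$. By \eqref{grad}, we can take $\Lambda=\Lambda_i:=\operatorname{diam}W_i$. This gives
\begin{equation}\label{ind}
I_1\le\mathcal C'\sum_j\sum_i\Big(\int\Psi_{\chi_i}d\nu_{j,B_i}+\e^{1/2}m_i\Lambda_i^{k_j}e_j(B_i)\Big).
\end{equation}
We have $\|\chi_i\|_{C^2}\lesssim\e^{-16}$ and $\sum_i\Psi_{\chi_i}\le\Psi_\chi$. Fact (c) and Proposition \ref{egorov}(ii) therefore give
\begin{equation}\label{lossless}
\sum_i\int\Psi_{\chi_i}d\nu_{j,B_i}\le\int\Psi_\chi\,d\nu_j+C\e^{30n-8n-16}e_j .
\end{equation}
The last term is $O(\e^2e_j)$, and the coefficient of the main term is exactly $1$.

It remains to sum the second terms in \eqref{ind}. For a $k_j$-plane $\Pi$ with direction $N$, roundness gives $\Lambda_i^{k_j}\lesssim K^n|\pi_NW_i|$. If $r\le r_i\le2r$, it also gives
$$w\Big(\frac{\dist(x_i,\Pi)}{r_i}\Big)\lesssim K^n\int_{\R^n}1_{\{(\Pi+z)\cap Q_i\ne\emptyset\}}\,r^{-n}w(z/r)\,dz .$$
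To see this, integrate only over $z\in Q_i-x^*$, where $x^*$ is the point of $\Pi$ nearest to $x_i$. Now apply Lemma \ref{pack} to $\Pi+z$. By Fact (c), $\Psi_\chi(\Pi+z)\le\Psi_\chi(\Pi)+C\e^{-1}|z|$. There are $O(\log R)$ dyadic values of $r$, all at most $\e^3$. Hence
$$\sum_im_i\Lambda_i^{k_j}w\Big(\frac{\dist(x_i,\Pi)}{r_i}\Big)\lesssim K^{2n}\log R\,\big(\Psi_\chi(\Pi)+\e^2\big).$$
Integrating against $\nu_j$ and using \eqref{child}, we find
$$\sum_im_i\Lambda_i^{k_j}e_j(B_i)\lesssim\e^{-1/4}\log R\,\Big(\int\Psi_\chi\,d\nu_j+\e^2e_j\Big).$$
Substitute this and \eqref{lossless} into \eqref{ind}.
\end{proof}

\begin{lemma}\label{ecc}
$\displaystyle I_2\lesssim\mathcal C'K^{-\kappa/P}\sum_j\Big(\int\Psi_\chi\,d\nu_j+\e^2e_j\Big)$.
\end{lemma}

\begin{proof}
Let $\nu_{ij}$ be the restriction of $\nu_j$ to the planes meeting $4Q_i$, and put $s=\e^9$. The other planes are at distance at least $c\e^8$ from $3Q_i$. So \eqref{child} gives
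$$e_j(B(x,s))\lesssim\int w\big(\dist(x,\Pi)/s\big)d\nu_{ij}+\e^{20n}e_j\qquad\text{for }x\in3Q_i .$$
We can absorb the last term into the integral by adding to $\nu_{ij}$ a measure on parallel planes of mass $O(s^{-n}\e^{20n}e_j)$. Then \eqref{local} and \eqref{flat} yield
\begin{align*}
\int_{2Q_i}F^P&\lesssim s^{-n}\int_{3Q_i}\|F\|_{L^P(B(x,s/2))}^Pdx\\
&\lesssim(\mathcal C')^P\prod_j\big(|\nu_{ij}|+\e^{11n}e_j\big)^{p_j}.
\end{align*}
By \eqref{area} and \eqref{grad}, we have $\int_{2Q_i}\det D^2\phi\lesssim|W_i|$. Put $b_{ij}=\inf_{N\in\mathcal N_j}|\pi_NW_i|\lesssim1$. If $i$ is eccentric, Fact (a) gives
$$|W_i|^\theta\lesssim K^{-\kappa/P}\prod_jb_{ij}^{p_j/P}.$$
By H\"older's inequality and the arithmetic-geometric mean inequality,
$$\int\chi_iF(\det D^2\phi)^\theta\lesssim\mathcal C'K^{-\kappa/P}\sum_jm_ib_{ij}\big(|\nu_{ij}|+\e^{11n}e_j\big).$$
Lemma \ref{pack}, integrated against $\nu_j$, bounds $\sum_im_ib_{ij}|\nu_{ij}|$ by a constant times $\int\Psi_\chi d\nu_j+\e^2e_j$. The other terms add up to $O(\e^{3n}e_j)$.
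\end{proof}

Lemmas \ref{round} and \ref{ecc} give \eqref{goal}. This proves Proposition \ref{step}, and with it Theorem \ref{strong}.

\section{Proof of Theorem \ref{loglog}}

We no longer assume simplicity. We shall cut the submanifolds into pieces so flat that each range of scales costs only a factor $1+O(1/\log\log R)$.

In the coordinates attached to $N_j$, put $L_v(y,t)=y+vt$ and $J_vt=(-vt,t)$. Then $\Delta_{L_v}(A)=\det(J_v^*AJ_v)$. For a tuple $\mathbf v=(v_j)$ in a small compact neighbourhood of $0$, let $\BL(\mathbf v)$ be the constant of the datum $(L_{v_j})$. We use the effective version of Lieb's theorem proved in \cite[Theorem 1.3]{BBBCF}: for small $\delta>0$, and uniformly in $\mathbf v$, there are positive definite $A_j$ with $\|A_j^{\pm1}\|\le\delta^{-C}$ and
\begin{equation}\label{lieb}
\prod_j(\det A_j)^{p_j}\ge(1-\delta^2)\BL(\mathbf v)^2\det A,\qquad A=\sum_jp_jL_{v_j}^*A_jL_{v_j}.
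\end{equation}

We first sharpen the flat case of Theorem \ref{kak} by taking a Gaussian target, as in \cite{Barthe}.

\begin{proposition}\label{sharp}
There is $C_1$ such that, if $\delta$ is small and $|v_{j,\omega}-v_j^0|\le\delta^{C_1}$ for all $j,\omega$, then
$$\int_{\R^n}\prod_j\Big(\int f_{j,\omega}(L_{v_{j,\omega}}x)\,d\mu_j\Big)^{p_j}dx\le(1+C\delta)\BL(\mathbf v^0)\prod_j\Big(\int\|f_{j,\omega}\|_1d\mu_j\Big)^{p_j}.$$
\end{proposition}

\begin{proof}
Put $\Theta_{\mathbf v}(A)=(\det A)^{1-P}\prod_j\Delta_{L_{v_j}}(A)^{p_j}$. By \eqref{amgm}, $\Theta_{\mathbf v}\ge\BL(\mathbf v)^{-2}$. For the matrix $A$ of \eqref{lieb}, we have $\sum p_j\tr(A_jL_{v_j}A^{-1}L_{v_j}^*)=n$. The arithmetic-geometric mean inequality then gives
$$\Theta_{\mathbf v}(A)\le(1+2\delta^2)\BL(\mathbf v)^{-2}.$$
Also $\|A^{\pm1}\|\le\delta^{-C}$, and for such matrices $\log\Theta_{\mathbf v}(A)$ is $\delta^{-C}$-Lipschitz in $\mathbf v$.

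Take $C_1$ large, let $|v_j-v_j^0|\le\delta^{C_1}$ for all $j$, and compare the matrices belonging to $\mathbf v$ and to $\mathbf v^0$. We obtain $\BL(\mathbf v)=(1+O(\delta^2))\BL(\mathbf v^0)$. Moreover, the matrix $A$ belonging to $\mathbf v^0$ minimizes $\log\Theta_{\mathbf v}$ up to $O(\delta^2)$. Fix this $A$.

Let $\pi_j$ be the orthogonal projection onto $A^{1/2}\ker L_{v_j}$, and put $Z=\sum p_j\pi_j-(P-1)I$. For small symmetric $Y$,
$$-C\delta^2\le\log\Theta_{\mathbf v}\big(A^{1/2}(I+Y)A^{1/2}\big)-\log\Theta_{\mathbf v}(A)=\tr(YZ)+O(|Y|^2).$$
Taking $Y=-cZ$ gives $|Z|\lesssim\delta$.

Let $h_{j,v}$ be the centred Gaussian density on $\R^{k_j}$ with covariance $J_v^*AJ_v$. Then
$$h_{j,v_j}(J_{v_j}^*q)=(2\pi)^{-k_j/2}\Delta_{L_{v_j}}(A)^{-1/2}\exp\big(-\tfrac12|\pi_jA^{-1/2}q|^2\big).$$
Let $G$ be the Gaussian density with covariance $(1-C\delta)A$, restricted to a large ball and renormalized. By \eqref{scale} and the bound on $Z$, after increasing the constant,
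\begin{equation}\label{gauss}
\prod_jh_{j,v_j}(J_{v_j}^*q)^{p_j}\ge(1-C\delta)\BL(\mathbf v^0)\,G(q)^{P-1}.
\end{equation}

Normalize $\int\|f_{j,\omega}\|_1d\mu_j=1$. Let $H^P$ be a bounded, compactly supported truncation of the integrand on the left of the proposition. Solve \eqref{ma} with $M=H^P/\int H^P$. Apply \eqref{area} on the fibres of $L_v$ to the mollifications of $\phi$, and use Fatou's lemma. For $f\ge0$ this gives
$$\int_{\R^n}f(L_vx)\,h_{j,v}(J_v^*\nabla\phi)\,\Delta_{L_v}(D^2\phi)\,dx\le\|f\|_1 .$$
Integrate in $\omega$ and use H\"older's inequality with exponents $P/p_j$. By \eqref{amgm} and \eqref{gauss},
$$1\ge\Big(\frac{1-C\delta}{\BL(\mathbf v^0)}\Big)^{1/P}\int HM^\theta=\Big(\frac{1-C\delta}{\BL(\mathbf v^0)}\int H^P\Big)^{1/P}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{loglog}]
Let $\delta=c/\log\log R$ with $c$ small. Split each $f_j$ into $\delta^{-C}$ pieces supported in balls of radius $\rho$, where $\rho^\alpha=c\delta^{C_1}$. It suffices to treat one piece of each $f_j$.

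Multiply the difference between $g_j$ and its tangent affine function at the centre of the piece by a cutoff at scale $\rho$. This does not change $\mathcal E_jf_j$, and the H\"older seminorm of $\nabla g_j$ stays bounded. Now $|\nabla g_j-v_j^0|\le\delta^{C_1}$ everywhere. We define $u_j$, $e_j$ and $\nu_{j,B}$ with this $g_j$. Proposition \ref{egorov} holds with uniform constants, since its proof uses only the bounds on $\nabla g_j$.

We localize with near extremizers, as in \cite{BBBCF}. Truncate the Gaussians in \eqref{lieb} and dilate them by a common factor. This gives probability densities $\psi_j$, supported in unit balls and with Lipschitz constants at most $\delta^{-C}$, such that
$$\Gamma(x)=\prod_j\psi_j(L_{v_j^0}x)^{p_j}$$
is supported in the unit ball and $\int\Gamma\ge(1-\delta)\BL(\mathbf v^0)$. This exponent $C$ does not depend on $C_1$. So we may take $C_1$ so large that $\delta^{C_1}\operatorname{Lip}\psi_j\le\delta^2$.

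For a plane $\Pi=\{L_vx=z\}$, write $\Pi(x)=z-L_vx$. Define
$$a_j(x,s)=\int\psi_j(\Pi(x)/s)\,d\nu_{j,B(x,s)}+\delta\,e_j(B(x,s)).$$
Let $s\ge\delta^{-C_2}$ with $C_2$ large, $r=s^{-\gamma}$ and $B=B(x_0,s)$. For $x\in B$, Proposition \ref{egorov} gives
$$a_j(x,rs)\le\int(\psi_j+C\delta w)\big(\Pi(x)/rs\big)d\nu_{j,B}+r^{n+1}e_j(B).$$
For $x\in B$ and every slope $v$ that occurs in $\nu_{j,B}$, we also have
$$\psi_j\big(L_{v_j^0}(x-x_0)/s\big)\le\big(\psi_j+\delta^21_{B(0,2)}\big)\big(L_v(x-x_0)/s\big).$$
So on $B$, the product of the two left sides is bounded by a superposition of functions of $L_vx$, as in Proposition \ref{sharp}. The sum of their $L^1$ norms is at most
$$(rs)^{n_j}\Big[(1+C\delta)\int\psi_j(\Pi(x_0)/s)\,d\nu_{j,B}+C\big(\delta^2+r\operatorname{Lip}\psi_j+r\big)e_j(B)\Big].$$
This is at most $(1+C\delta)(rs)^{n_j}a_j(x_0,s)$. Proposition \ref{sharp} therefore yields
$$\int\Gamma\Big(\frac{x-x_0}s\Big)\prod_ja_j(x,rs)^{p_j}dx\le(1+C\delta)\BL(\mathbf v^0)(rs)^n\prod_ja_j(x_0,s)^{p_j}.$$
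Put $\mathcal J(s,T)=s^{-n}\int_{B(0,T)}\prod_ja_j(x,s)^{p_j}dx$. Integrating over $x_0\in B(0,T+s)$, we obtain
$$\mathcal J(s^{1-\gamma},T)\le(1+C\delta)\,\mathcal J(s,T+s).$$
Apply this to $s=R,R^{1-\gamma},R^{(1-\gamma)^2},\dots$ until the scale reaches a value $s_*<\delta^{-C_2}$. There are $O(1/\delta)$ steps, and the scales add up to $O(R)$. Hence
$$\mathcal J(s_*,R)\lesssim\mathcal J(R,CR)\lesssim\delta^{-C}\prod_j\|f_j\|_2^{2p_j}.$$
By Proposition \ref{egorov}(i), $|\mathcal E_jf_j(x)|^2\lesssim\delta^{-1}a_j(x,s_*)$. Thus \eqref{fbl} holds with $C(R)\lesssim\delta^{-C}$.
\end{proof}

\end{document}
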